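\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\PQ}{\mathsf{PQ}}
\newcommand{\PL}{\mathsf{PL}}
\newcommand{\Alg}{\mathsf{Alg}}
\newcommand{\Agree}{\mathsf{Agree}}
\newcommand{\Try}{\mathsf{Try}}
\newcommand{\call}{\operatorname{call}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\nxt}{\operatorname{next}}
\newcommand{\Ev}{\operatorname{Ev}}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}

\title{Pivoted Quorums: The Weakest Failure Detector for\\ $k$-Set Agreement in Message Passing}
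\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fault-tolerant session types keep the roles of a session in a common branch by assuming strong guarantees about failures. It is natural to ask which guarantees are really needed when processes crash and messages are lost. Keeping $n$ roles within at most $k$ branches is the $k$-set agreement problem. Its weakest failure detector in message-passing systems was known for $k=1$ and $k=n-1$. The values in between have been a long-standing open problem.

We determine the weakest failure detector for all $k$ and in all environments. It announces weighted quorums such that disjoint quorums have total weight at most $k$, and some correct process belongs to every heaviest packing of the quorums that are announced forever. It has an equivalent form with finite range, and it is the same for reliable and for fair-lossy links. As an application we compute, for every family of possible sets of correct processes, the least $k$ for which $k$-set agreement is solvable without a failure detector.
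\end{abstract}

\section{Introduction}

Multiparty session types describe a protocol by a global type and guarantee that well-typed processes follow it \cite{HYC16}. Where the global type branches, the roles have to continue consistently. Without failures it is enough to send them a label. With crashes and message loss, branching becomes an agreement problem, and such problems are solvable only under assumptions on the system.

Peters, Nestmann, and Wagner \cite{PNW23} make these assumptions explicit. The semantics of their fault-tolerant multiparty session types (FTMPST) is guarded by \emph{failure patterns}, which stand for failure detectors and for requirements such as a bound on the number of crashes. They prove progress under one set of conditions on these patterns, and they point out that meeting the conditions might take a perfect failure detector or a solution of consensus. They ask for minimal requirements, and they ask how far branching can be carried over to message loss.

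In the theory of distributed algorithms, the question for minimal requirements has a precise form. A failure detector is the \emph{weakest} for a problem if it solves the problem and can be emulated from every other detector that does \cite{CHT96}. Suppose that each of $n$ roles proposes a branch, that every surviving role has to enter a proposed branch, and that at most $k$ branches may be entered. This is \emph{$k$-set agreement} \cite{Cha93}. Its weakest failure detector is known for all $k$ if processes share memory. For message passing, the setting of session types, it is known for $k=1$ and $k=n-1$. To our knowledge the case $1<k<n-1$ has remained open, despite a series of attempts \cite{CZCL07,BR11,BT10,BRS11,MRS12,BRS14}.

We solve this problem. Our detector $\PQ_k$, for \emph{pivoted quorums}, announces sets of processes with positive integer weights. It satisfies three conditions:
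\begin{enumerate}
\item Pairwise disjoint announced sets have total weight at most $k$.
\item The sets that are announced infinitely often contain only correct processes.
\item Some process is covered by every heaviest disjoint collection of the sets that are announced infinitely often.
\end{enumerate}
We prove that $\PQ_k$ is the weakest failure detector for $k$-set agreement, for every $k$ and under every assumption on the number and timing of crashes (Theorem~\ref{thm:main}). The result holds with and without message loss. It concerns all algorithms, typed or not, and all requirements that can be expressed by a failure detector and a set of admissible crash patterns.

\subsection{Related Work}

FTMPST were extended by loops with global escapes in \cite{BLP25}. Other session type systems treat crashes \cite{BHYZ23} or time-outs and message loss \cite{LD23}. These works prove properties of well-typed systems from given assumptions on failure detection. We ask which assumptions no algorithm can avoid.

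Failure detectors were introduced in \cite{CT96}. With a correct majority, the eventual leader $\Omega$ is the weakest for consensus \cite{CHT96}. In general it has to be paired with the quorum detector $\Sigma$ \cite{DFG10}. For $(n-1)$-set agreement with any number of crashes, the weakest is the loneliness detector \cite{DFGT08}. In shared memory, the weakest for $k$-set agreement is anti-$\Omega_k$ \cite{Zie10,GK11}.

For message passing and general $k$, Bonnet and Raynal \cite{BR11} show that $\Sigma_k$ is necessary. This detector outputs quorums of which no $k+1$ are pairwise disjoint. They also propose a candidate, equivalent to $(\Sigma_k,\Omega_k)$, whose quorums eventually all meet a fixed set of $k$ processes. For $k=1$ our detector is essentially theirs. For $1<k<n-1$ their candidate is too weak \cite{BT10,BRS11}. Sufficient detectors are given in \cite{CZCL07,BT10,MRS12,BRS14}, without matching necessity results. Jayanti and Toueg \cite{JT08} show, in a variant of the model, that every solvable problem has a weakest detector. Their argument does not identify the information about crashes that a particular problem needs.

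We build on several ideas from these works. Values that climb through positions, in steps that become finer from round to round, are due to Bouzid and Travers \cite{BT10}. Bounding the number of values by a function of the participating set is the adaptive set consensus of shared memory \cite{KR17}. Detectors that output counters go back to \cite{ACT97}, and sorting by counters is used in \cite{Zie10}. Our extraction samples the given detector as in \cite{CHT96} and merges runs of disjoint groups as in \cite{EHT07,BR11}. Like Gafni and Kuznetsov \cite{GK11}, it uses the BG simulation \cite{BG93}, and its recursive schedules resemble those for shared-memory adversaries in \cite{GK10}. The new ingredients are the pivot condition, a way to combine adaptive routines without counting a process twice (Lemma~\ref{lem:cut}), and schedules whose resilience adds up over disjoint groups and can be tested from samples (Section~\ref{sec:plans}).

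\subsection{Summary}

Section~\ref{sec:branching} explains informally what makes branching difficult. Section~\ref{sec:model} defines the model and the detector. Section~\ref{sec:sufficient} solves $k$-set agreement with $\PQ_k$. Section~\ref{sec:necessary} emulates $\PQ_k$ from any detector that solves $k$-set agreement. Section~\ref{sec:application} applies the result to systems without failure detectors.

\section{Branching despite Failures}
\label{sec:branching}

The weakly reliable branching of FTMPST places a label in the queues of all receivers in one step. The label cannot be lost. Under the conditions of \cite[Section~5]{PNW23}, a receiver takes the default branch $l_d$ only if the sender has crashed and the queue is empty. These assumptions already contain consensus. Let $G_{n+1}=\mathtt{end}$ and
\[
G_i \;=\; i \to_{\mathrm{w}} \{1,\dots,n\}\setminus\{i\} : \mathit{Zero}.\mathtt{end} \oplus \mathit{One}.\mathtt{end} \oplus l_d.G_{i+1}.
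\]
In a session of type $G_1$, let role $i$ select its own input when it reaches $G_i$. All surviving roles then follow the first role that selects before it crashes. To learn what branching costs, we therefore start below this abstraction, from point-to-point messages that may be lost.

There are two well-known reasons why roles end up in different branches. The first is \emph{partition}. A group that may consist of all survivors has to decide alone. If there are several disjoint groups of this kind, the numbers of values that they can decide add up. The second is \emph{contention}. Even a group that stays connected cannot always agree if it must not wait for any particular member.

The two reasons interact. Suppose that, whichever member a group loses, the rest can split into subgroups that together decide $m$ values. Then the group itself can be driven to decide $m+1$ values. It may in turn be one side of a larger partition, and so on. In our detector, the weight of a quorum is the number of values charged to it. The first condition limits partition. The third condition says that the escalation by contention has stopped: there is a member without which the total weight cannot be reached.

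\section{Failure Detectors and Pivoted Quorums}
\label{sec:model}

We use the asynchronous model of \cite{CT96,CHT96}. The processes are $\Pi=\{1,\dots,n\}$, and $1\le k<n$. We write $W-p$ for $W\setminus\{p\}$.

A \emph{crash pattern} is a non-decreasing function $F\colon\mathbb{N}\to 2^{\Pi}$, where $F(t)$ is the set of processes that have crashed by time $t$. The processes that never crash are \emph{correct}. We denote their set by $C$ and assume $C\neq\emptyset$. An \emph{environment} $\cE$ is a set of crash patterns. A \emph{failure detector} $D$ assigns to each $F$ a non-empty set $D(F)$ of \emph{histories}. A history $H$ gives a value $H(p,t)$ for each process $p$ and time $t$.

An algorithm consists of one deterministic automaton per process. In a \emph{step} at time $t$, a process $p\notin F(t)$ receives a finite set of messages, reads $H(p,t)$, changes its state, and sends finitely many messages. A message is received at most once, and only after it was sent. A \emph{run} with $F$ and $H\in D(F)$ is a sequence of steps at strictly increasing times in which every correct process takes infinitely many steps. Links are \emph{reliable} if every message to a correct process is received. They are \emph{fair-lossy} if a correct process receives infinitely many messages from every process that sends it infinitely many. Reliable links are fair-lossy, and every finite sequence of steps extends to a run with reliable links. Our results also hold with one message per step: an algorithm for that model runs in ours by buffering, and our algorithms do not depend on how messages are grouped.

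In \emph{$k$-set agreement} every process has an input from a set $V\supseteq V_0=\{0,\dots,k\}$ and may irrevocably decide a value. We require:
\begin{description}
\item[Termination.] Every correct process decides.
\item[Agreement.] At most $k$ values are decided, counting the decisions of crashed processes.
\item[Validity.] Every decided value is an input.
\end{description}
A detector $D$ \emph{solves} the problem in $\cE$ if some algorithm using $D$ has these properties in all runs with $F\in\cE$. A detector $D'$ can be \emph{emulated} from $D$ in $\cE$ if some algorithm using $D$ maintains output variables whose values form a history in $D'(F)$, in every run with $F\in\cE$.

All our algorithms communicate in the same way. Each process keeps a growing set of \emph{known} records. In every step it adds the records that it receives and sends the whole set to all processes, including itself. To \emph{publish} a record is to add it to this set. With fair-lossy links, a record that is known to one correct process is eventually known to all correct processes. In the terms of FTMPST, the communication structure is a single loop of unreliable communications.

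\begin{defi}[Packing, Pivot]
A \emph{weighted quorum} is a pair $(Q,w)$ with $\emptyset\ne Q\subseteq\Pi$ and $w\in\{1,\dots,k\}$. A \emph{packing in $W$} is a set of weighted quorums whose first components are pairwise disjoint subsets of $W$. Its weight is the sum of their weights. For a set $\cQ$ of weighted quorums, $\nu_{\cQ}(W)$ is the largest weight of a packing in $W$ with members from $\cQ$. A process $\ell$ is a \emph{pivot} of $\cQ$ if $\nu_{\cQ}(\Pi-\ell)<\nu_{\cQ}(\Pi)$.
\end{defi}

The number $\nu_{\cQ}(W)$ is monotone in $\cQ$ and in $W$. Moreover,
\begin{equation}
\label{eq:super}
\textstyle\sum_i \nu_{\cQ}(P_i)\le\nu_{\cQ}(P)\qquad\text{for pairwise disjoint sets } P_i\subseteq P .
\end{equation}

\begin{defi}[Pivoted Quorums]
\label{def:pq}
A history of $\PQ_k$ gives every process one counter in $\mathbb{N}$ per weighted quorum. Counters never decrease. A weighted quorum is \emph{announced} if its counter is positive at some process at some time. It is \emph{recurrent} if its counter is unbounded at some correct process. The set $\cA$ of announced and the set $\cR$ of recurrent weighted quorums satisfy:
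\begin{description}
\item[Packing.] $\nu_{\cA}(\Pi)\le k$.
\item[Completeness.] $Q\subseteq C$ for all $(Q,w)\in\cR$.
\item[Pivot.] $\cR$ has a pivot.
\end{description}
\end{defi}

A pivot lies in a recurrent quorum and is therefore correct. The detector does not name a pivot, and it does not say which quorums are recurrent.

\subsection{Examples}

We say that a process \emph{announces} a weighted quorum when it increases its counter.

Suppose that we have $\Sigma_k$ and $\Omega$. The former outputs quorums that eventually contain only correct processes and of which no $k+1$ are pairwise disjoint. The latter eventually outputs the same correct leader everywhere. A process with quorum $Q$ and leader $\ell$ announces $(Q\cup\{\ell\},1)$. This emulates $\PQ_k$, with the eventual leader as a pivot.

Suppose instead that there is no detector, but fewer than $k$ processes crash. For every $Q$ with $|Q|>n-k$, a process announces $(Q,|Q|-n+k)$ whenever it has received a new message from each member of $Q$. Such a quorum is recurrent iff $Q\subseteq C$. A non-empty packing in $W$ has weight at most $|W|-n+k$. So Packing holds, and every correct process is a pivot.

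Finally, let $n=3$. If the three sets of size two are recurrent with weight $1$, they have no pivot. Adding $(\Pi,2)$ creates a pivot but raises the packing weight to $2$. This reflects that one crash rules out consensus and still permits $2$-set agreement.

\subsection{Lists}

Our algorithm needs only the order of the counters. This gives a form of the detector with finite range.

\begin{defi}[Pivoted Lists]
\label{def:pl}
A history of $\PL_k$ gives every process, at every time, a list of distinct weighted quorums. There are sets $\cA$ and $\cR$ that satisfy Packing, Completeness, and Pivot, and there is a list $L_0$, such that
\begin{enumerate}
\item all entries of all lists belong to $\cA$, and
\item from some time on, the list of every correct process is an ordering of $\cR$ followed by $L_0$. The ordering of $\cR$ may depend on the process and the time.
\end{enumerate}
\end{defi}

\begin{lem}[Lists]
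\label{lem:lists}
$\PL_k$ can be emulated from $\PQ_k$ with fair-lossy links.
\end{lem}

\begin{proof}
Processes publish the counters that they read. For each weighted quorum, a process takes the largest value it knows. It lists the quorums with a positive value in decreasing order and breaks ties by a fixed order. For a recurrent quorum, the value tends to infinity at all correct processes. For any other quorum only finitely many values are published, so the value converges to the same number at all correct processes. The non-recurrent quorums with a positive limit form $L_0$.
\end{proof}

\section{Set Agreement with Pivoted Quorums}
\label{sec:sufficient}

The algorithm is composed of \emph{routines}. Each instance of a routine has a unique name, which is attached to its records. A process \emph{calls} an instance at most once, with one argument, and the instance \emph{returns} at most one value to it. In each later step the process performs one move of the instance, even after a value was returned or the value is no longer needed. At any time a process has called only finitely many instances.

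Fix a run with fair-lossy links. For an instance $O$, let $\call(O)$ be the set of processes that ever call it, and let $\out(O)$ be the set of values that it returns. Note that $|\out(O)|\le n$. The instance is \emph{valid} if every returned value is the argument of an earlier call. It is \emph{live} if $C\subseteq\call(O)$ implies that it returns at every correct process.

\subsection{Switches}

A \emph{switch} combines routines when it is only eventually known which of them will return. It is given by a finite non-empty set $T$ of \emph{tags}, a routine $O_\tau$ for each $\tau\in T$, and a rule by which a caller computes a tag, its current \emph{advice}.

Let $\tau_1,\tau_2,\dots$ enumerate $T$ cyclically, and let $\varepsilon_r=(n+2)^{-r}$ for $r\ge0$. For every $r\ge1$ and every multiple $x$ of $\varepsilon_r$ with $0\le x<1$, the \emph{cell} $[r,x]$ is a separate instance of $O_{\tau_r}$.

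The \emph{state} $(r,x,v)$ of a caller consists of a round, a level, and a value. It is initially $(1,0,v)$, where $v$ is the argument. Every state that a process takes is published. A move of process $p$ is as follows.
\begin{enumerate}
\item For each known state $(r',x',v')$ in turn, change the current state $(r,x,v)$ to $(\max(r,r'),x',v')$ if $x'>x$, and to $(\max(r,r'),x,v)$ otherwise.
\item If the advice differs from $\tau_r$, change the state to $(r+1,x,v)$. Otherwise, if $x<1$, call $[r,x]$ with $v$ unless this was done before, and if $[r,x]$ has returned $u$ to $p$, change the state to $(r,x+\varepsilon_r,u)$.
\item If $x=1$ and $p$ has not returned yet, return $v$.
\end{enumerate}

The round and the level of a process never decrease. In round $r$ the level is a multiple of $\varepsilon_r$ between $0$ and $1$. A state $(r,x,v)$ with $x>0$ arises in one of two ways. Either it is \emph{inherited} from an earlier state $(r',x,v)$ with $r'\le r$, or it is \emph{advanced}, which means that $v$ was returned by $[r,x-\varepsilon_r]$. If all cells are valid, then so is the switch, by induction on the order in which states are taken.

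\begin{lem}[Stable Advice]
\label{lem:stable}
Suppose that, if all correct processes call the switch, then they all eventually keep the same advice $\tau$, and all cells with tag $\tau$ are live. Then the switch is live.
\end{lem}

\begin{proof}
Let all correct processes call the switch. Take a time after which the other processes have crashed and the advice is $\tau$. Choose a round with tag $\tau$ that is at least as large as every round reached so far. No process ever exceeds this round. Hence only finitely many pairs of round and level occur. Since states are published, all correct processes end in the same round $r$ and on the same level $x$. By item~2, $\tau_r=\tau$. If $x<1$, then all correct processes call $[r,x]$, this cell returns, and their level increases. So $x=1$, and they return.
\end{proof}

The next lemma is the key to agreement. Many cells may return values, but all results of the switch can be charged to cells that have no caller in common. In each round we find a cell that returns every value returned by its predecessor. We choose these cells at decreasing levels, whereas a process only moves upwards.

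\begin{lem}[Disjoint Cut]
\label{lem:cut}
Let $O$ be a switch whose cells are valid. There are cells $O_1,O_2,\dots$ such that the sets $\call(O_r)$ are pairwise disjoint subsets of $\call(O)$ and $\out(O)\subseteq\bigcup_r\out(O_r)$.
\end{lem}

\begin{proof}
We define multiples $a_r$ of $\varepsilon_r$ and put $x_r=a_r+\varepsilon_r$. Let $a_0=0$, so that $x_0=1$. Given $a_{r-1}$, let $y_i=a_{r-1}+i\varepsilon_r$ for $0\le i\le n+1$. All these levels are smaller than $x_{r-1}\le 1$.

For $i\ge1$, the level $y_i$ is not a multiple of $\varepsilon_{r-1}$, so it does not occur in rounds before $r$. Following inheritance backwards, the value of every state in round $r$ on level $y_i$ was therefore returned by $[r,y_{i-1}]$. By validity of the cells,
\[
\out([r,y_0])\supseteq\out([r,y_1])\supseteq\dots\supseteq\out([r,y_{n+1}]).
\]
These are $n+2$ sets of size at most $n$. Choose $i\ge 1$ with $\out([r,y_{i-1}])=\out([r,y_i])$ and put $a_r=y_{i-1}$. Then
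\[
a_r\ge a_{r-1},\qquad x_r<x_{r-1},\qquad \out([r,a_r])=\out([r,x_r]).
\]
Let $O_r=[r,x_r]$. A process that calls $O_j$ and $O_r$ with $j<r$ would have a lower level in a later round. Hence the sets $\call(O_r)$ are pairwise disjoint.

We claim that the value of every state with round at most $r$ and level greater than $a_r$ belongs to $\bigcup_{j\le r}\out(O_j)$. The proof is by induction on $r$ and, for fixed $r$, on the order in which states are taken. For $r=0$ there are no such states. For $r\geq 1$, consider a state with level $x>a_r$ and value $v$.
\begin{description}
\item[Case: the round is smaller than $r$.] Since $x>a_r\ge a_{r-1}$, the claim for $r-1$ applies.
\item[Case: the round is $r$ and the state is inherited.] The claim applies to the earlier state.
\item[Case: the round is $r$ and the state is advanced.] Then $v$ was returned by $[r,x-\varepsilon_r]$, and $x-\varepsilon_r\ge a_r$. If $x-\varepsilon_r=a_r$, then $v\in\out([r,a_r])=\out(O_r)$. Otherwise, by validity of the cell, $(r,x-\varepsilon_r,v)$ is an earlier state to which the claim applies.
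\end{description}
Every value returned by $O$ belongs to a state in some round $r$ on level $1>a_r$. So the claim implies the lemma.
\end{proof}

\subsection{Adaptive Agreement}

Assume a history of $\PL_k$ with the sets $\cA$ and $\cR$. For every set $\cQ$ of weighted quorums and every $W\subseteq\Pi$ we define a routine $\Agree(\cQ,W)$, by recursion on $|W|$. It never returns more values than its callers can pack from $\cQ$, and it is live if $\cR\subseteq\cQ$ and $C\subseteq W$. Calls by processes outside $W$ have no effect.

If $\nu_{\cQ}(W)=0$, then $\Agree(\cQ,W)$ never returns. Otherwise it is the following switch among the processes of $W$.
\begin{description}
\item[Tags.] The tags are the pairs $(\ell,\cQ')$ of a process $\ell\in W$ and a set $\cQ'$ of weighted quorums with
\begin{equation}
\label{eq:tag}
\nu_{\cQ'}(W-\ell)<\nu_{\cQ}(W).
\end{equation}
\item[Advice.] Take the longest prefix of the current list whose set $\cQ'$ of entries occurs in a tag, and the least $\ell$ such that $(\ell,\cQ')$ is a tag. The empty prefix always qualifies.
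\item[Routines.] The routine for $(\ell,\cQ')$ is $\Try(\cQ,W,\ell,\cQ')$.
\end{description}
A process $p\in W$ that calls $\Try(\cQ,W,\ell,\cQ')$ with $v$ proceeds in two phases.
\begin{description}
\item[In Phase 1] it publishes $(p,v)$ and calls an instance of $\Agree(\cQ',W-\ell)$ with $v$. It waits until this instance returns a value $u$ or a record $(\ell,u)$ is known. The first such $u$ is its \emph{candidate}.
\item[In Phase 2] it calls a switch with its candidate. The tags of this switch are the processes $q\in W$, and the routine for $q$ is $\Agree(\cQ,W-q)$. Let $S_p$ be the set of processes whose record from Phase~1 is currently known to $p$. The advice is $\min(W\setminus S_p)$, or $\ell$ if $S_p=W$. The process waits until the switch returns or $S_p=W$. In the first case it returns the result of the switch, and in the second case its candidate.
\end{description}

Phase~1 reduces the number of values to what $W$ as a whole can afford. Phase~2 either confirms that all of $W$ takes part or continues with a smaller set.

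\begin{lem}[Adaptive Bound]
\label{lem:bound}
Every instance $O$ of $\Agree(\cQ,W)$ or of $\Try(\cQ,W,\ell,\cQ')$ is valid and satisfies $|\out(O)|\le\nu_{\cQ}(\call(O)\cap W)$.
\end{lem}

\begin{proof}
The proof is by induction on $|W|$. If $\nu_{\cQ}(W)=0$, in particular if $W=\emptyset$, then there are no tags and nothing is returned. Otherwise let $P=\call(O)\cap W$. We treat $\Try$ first. It is valid, because it only passes on arguments and results of valid instances.
\begin{description}
\item[Case $\Try$ with $P=W$.] By the induction hypothesis and \eqref{eq:tag}, there are at most $1+\nu_{\cQ'}(W-\ell)\le\nu_{\cQ}(W)$ candidates. The switch of Phase~2 is valid, so every returned value is a candidate.
\item[Case $\Try$ with $P\ne W$.] Then $S_p=W$ never holds, and all returned values come from the switch. By Lemma~\ref{lem:cut} and the induction hypothesis, their number is at most $\sum_r\nu_{\cQ}(P_r)$ for pairwise disjoint sets $P_r\subseteq P$. By \eqref{eq:super}, this is at most $\nu_{\cQ}(P)$.
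\item[Case $\Agree$.] The cells are instances of $\Try$ with the same $\cQ$ and $W$. So the switch is valid, and the bound follows from the previous cases, Lemma~\ref{lem:cut}, and \eqref{eq:super}. \qedhere
\end{description}
\end{proof}

This bound does not depend on the detector. The pivot is needed only to find a tag that makes the routine return.

\begin{lem}[Progress]
\label{lem:progress}
If $\cR\subseteq\cQ$ and $C\subseteq W$, then every instance of $\Agree(\cQ,W)$ is live.
\end{lem}

\begin{proof}
The proof is by induction on $|W|$. Let $\ell_0\in C$ be a pivot of $\cR$. By Completeness,
\[
\nu_{\cR}(W-\ell_0)\le\nu_{\cR}(\Pi-\ell_0)<\nu_{\cR}(\Pi)=\nu_{\cR}(W)\le\nu_{\cQ}(W).
\]
So $(\ell_0,\cR)$ is a tag. From some time on, for each $j\ge|\cR|$, the prefix of length $j$ has the same set of entries at all correct processes and all times. Hence all correct callers eventually keep the same advice $(\ell,\cQ')$, and $\cR\subseteq\cQ'$. By Lemma~\ref{lem:stable}, it suffices to show that every instance of $\Try(\cQ,W,\ell,\cQ')$ is live. Let all correct processes call such an instance.

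If $\ell$ is correct, then its record becomes known to all correct processes. Otherwise $C\subseteq W-\ell$, and $\Agree(\cQ',W-\ell)$ is live by the induction hypothesis. In both cases all correct processes reach Phase~2.

The sets $S_p$ of the correct processes converge to the same set $S\supseteq C$. If $S=W$, then they all return. Otherwise their advice converges to $q=\min(W\setminus S)$, and $C\subseteq W-q$. By the induction hypothesis and Lemma~\ref{lem:stable}, the switch of Phase~2 returns at all correct processes.
\end{proof}

\subsection{Termination, Agreement, and Validity}

The algorithm is one more switch. Its tags are all sets $\cQ$ of weighted quorums, the routine for $\cQ$ is $\Agree(\cQ,\Pi)$, and the advice is the set of entries of the current list. Each process calls this switch with its input and decides the returned value.

\begin{thm}[Sufficiency]
\label{thm:sufficient}
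$\PL_k$ and $\PQ_k$ solve $k$-set agreement with fair-lossy links in every environment.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:lists} it suffices to consider $\PL_k$. Validity follows from Lemma~\ref{lem:bound}. The advice of the correct processes converges to one set that contains $\cR$, so termination follows from Lemmata~\ref{lem:stable} and \ref{lem:progress}.

For agreement, take the cells $O_r$ of Lemma~\ref{lem:cut}. A process calls a cell only if the tag of the cell is its advice. So the tag of every called cell is a subset of $\cA$. By Lemma~\ref{lem:bound}, \eqref{eq:super}, and Packing, the number of decided values is at most
\[
\sum_r|\out(O_r)|\le\sum_r\nu_{\cA}(\call(O_r))\le\nu_{\cA}(\Pi)\le k. \qedhere
\]
\end{proof}

\section{Extracting Pivoted Quorums}
\label{sec:necessary}

Let $\Alg$ solve $k$-set agreement with a detector $D$ and reliable links in an environment $\cE$. We emulate $\PQ_k$ from $D$ over fair-lossy links. The processes collect values of $D$ and use them to simulate $\Alg$ locally. Throughout this section we fix a run of the emulation with $F\in\cE$ and $H\in D(F)$.

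We use one external result, the impossibility of wait-free set agreement. In a \emph{snapshot memory}, each process writes to its own register and can atomically read all registers. Such a memory can be implemented wait-free from read/write registers \cite{AAD93}.

\begin{thm}[\cite{BG93,HS99,SZ00}]
\label{thm:waitfree}
Let $Z$ be a set of $w\ge1$ values. There is no algorithm for $w$ asynchronous processes with a snapshot memory such that, in every execution with inputs from $Z$, every process that keeps taking steps outputs a value, every output is an input, and fewer than $w$ distinct values are output.
\end{thm}

\subsection{Samples and Configurations}

In every step, a process $p$ reads a value $d$ of $D$ and publishes the \emph{sample} $s=(p,d,X)$. Here $X$ is the set of samples known to $p$, called its \emph{view}. We write $s'\prec s$ if $s'\in X$. In this case $s'$ was taken strictly before $s$. Views are finite and closed downwards under $\prec$, and the samples of one process are linearly ordered by $\prec$.

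Let $\cS$ be the set of samples that become known to a correct process. Every finite subset of $\cS$ is eventually contained in the view of every correct process. In particular, every correct process has a sample above all its members.

We describe a simulated step together with its causal past. The definition is by recursion along $\prec$.

\begin{defi}[Event, Configuration]
An \emph{event} is a tuple $e=(s,\sigma,U,v)$. It consists of a sample $s$, a finite configuration $\sigma$ called its \emph{past}, a \emph{mark} $U\subseteq\Pi$, and a \emph{value} $v\in V_0$. The samples of all events in $\sigma$ precede $s$. The event belongs to the process that took $s$.

A \emph{configuration} is a set of events that includes the past of each member and in which, of any two distinct events of one process, one lies in the past of the other.
\end{defi}

A \emph{$W$-event} is an event of a process in $W$. The \emph{slot} of an event of $p$ is $(p,i)$, where $i$ is the number of events of $p$ in its past. In a configuration, the events of $p$ form a chain with slots $(p,0),(p,1),\dots$. For a finite set $X$ of samples, $\Ev(X)$ is the set of events whose sample lies in $X$. It is finite, by induction along $\prec$. The configuration $\sigma\res W$ consists of the $W$-events of $\sigma$ and the events in their pasts. It has the same $W$-events as $\sigma$, and $(\sigma\res W)\res W'=\sigma\res W'$ for $W'\subseteq W$.

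An event $e$ of $p$ determines a step of $\Alg$, by recursion on its past. The step starts in the state reached by the last event of $p$ in the past of $e$. If there is none, it starts in the initial state whose input is the value of $e$. It receives all messages to $p$ that were sent, but not received, by events in the past of $e$. It reads the detector value in the sample of $e$. We say that $e$ \emph{decides} $u$ if $p$ has decided $u$ in the resulting state. A configuration decides $u$ if one of its events does. Marks have no influence on $\Alg$.

\begin{lem}[Simulation]
\label{lem:simulation}
Let $\sigma$ be a configuration.
\begin{enumerate}
\item If $\sigma$ is finite, then it decides at most $k$ values, and each of them is the value of an event in $\sigma$.
\item Suppose that, for each $p\in C$, the configuration has infinitely many events of $p$ and each of its events lies in the past of one of them. Then some $C$-event of $\sigma$ decides.
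\end{enumerate}
\end{lem}

\begin{proof}
Distinct events of $\sigma$ have distinct samples. Perform each event at the time at which its sample was taken. At this time its process has not crashed and $H$ has the required value. Every event comes after its past, and its past contains all earlier events of the same process. So we obtain a sequence of steps of $\Alg$ with $F$ and $H$.

For (1) let $\sigma\ne\emptyset$. Give the processes without events an input that is the value of an event in $\sigma$, and extend the sequence to a run with reliable links. The claim follows from agreement and validity of $\Alg$. For (2), the sequence is already a run with reliable links, since a message to a correct $p$ is received by the first event of $p$ whose past contains the sending event. The claim follows from termination of $\Alg$.
\end{proof}

\subsection{Plans}
\label{sec:plans}

A plan of weight $w$ schedules a group of processes while fewer than $w$ of them are blocked. It runs the group in round-robin order. If the next process is blocked, it splits the remaining processes into groups that do not hear from each other, and it continues in one of these groups.

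\begin{defi}[Plan]
A \emph{plan} is a tuple $\pi=(W,w,(\Gamma_\ell)_{\ell\in W})$ with a \emph{support} $\emptyset\ne W\subseteq\Pi$ and a \emph{weight} $w\in\{1,\dots,k+1\}$. Each $\Gamma_\ell$ is a set of plans whose supports are pairwise disjoint subsets of $W-\ell$ and whose weights sum to $w-1$.
\end{defi}

The definition is by recursion on $|W|$, so there are finitely many plans. We fix an order on them.

Let $\sigma$ be a finite configuration, let $B\subseteq\Pi$ satisfy $|B\cap W|<w$, and let $v\in V_0$. The \emph{due} process is the process $\ell\in W$ that has the fewest events with mark $W$ in $\sigma$, where ties go to the least process. We define the event $\nxt_\pi(\sigma,B,v)$.
\begin{itemize}
\item If $\ell\notin B$, it is $(s,\sigma\res W,W,v)$, where $s$ is the first sample of $\ell$ above all samples in $\sigma\res W$.
\item If $\ell\in B$, it is $\nxt_{\pi'}(\sigma,B,v)$ for the first plan $\pi'\in\Gamma_\ell$ whose support $W'$ and weight $w'$ satisfy $|B\cap W'|<w'$. Such a plan exists because $|B\cap(W-\ell)|<w-1$.
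\end{itemize}
The result depends only on $\sigma\res W$, $B\cap W$, and $v$. It is an event of a process $p\in W\setminus B$, its past is a subset of $\sigma$, and its slot is the first slot of $p$ that is unused in $\sigma$. The required sample may be missing. But if $W\subseteq C$ and all samples in $\sigma$ lie in $\cS$, then it exists and lies in $\cS$.

In a play, an opponent chooses the blocked processes and decides which of the proposed events take effect, and when. The opponent may also insert events from a finite initial supply.

\begin{defi}[Play]
Let $\pi$ have support $W$ and weight $w$, and let $X$ be a finite set of samples. A \emph{play} of $\pi$ with \emph{seed} $X$ is a finite or infinite sequence of triples $(\sigma_i,B_i,v_i)$ with \emph{proposals} $e_i=\nxt_\pi(\sigma_i,B_i,v_i)$ such that:
\begin{enumerate}
\item[(P1)] $\sigma_1\subseteq\sigma_2\subseteq\dots$ are finite configurations, $\sigma_i=\sigma_i\res W$, and no $W$-event of $\sigma_i$ decides.
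\item[(P2)] Every $W$-event of $\sigma_i$ belongs to $\Ev(X)\cup\{e_1,\dots,e_{i-1}\}$.
\item[(P3)] $B_i\subseteq W$, $|B_i|<w$, and $v_i\in V_0$.
\item[(P4)] For each slot there are at most $k+1$ indices $i$ such that $e_i$ has this slot.
\end{enumerate}
The plan is \emph{terminating} if $W\subseteq C$ and it has no infinite play with a seed $X\subseteq\cS$.
\end{defi}

If $W\subseteq C$ and $X\subseteq\cS$, then all samples in a play lie in $\cS$. A play with seed $X$ is also a play with every larger seed.

We prove three facts about terminating plans. The first will yield the pivot. An infinite play either schedules all correct processes fairly or contains an infinite play of a smaller plan.

\begin{lem}[Escalation]
\label{lem:escalation}
Let $\pi=(C,w,(\Gamma_\ell)_{\ell\in C})$ be a plan. If all plans in all sets $\Gamma_\ell$ are terminating, then so is $\pi$.
\end{lem}

\begin{proof}
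Assume an infinite play with seed $X\subseteq\cS$, and consider the configuration $\sigma=\bigcup_i\sigma_i$. Since the plans nested in $\pi$ have smaller supports, $e_i$ has mark $C$ iff the due process is not in $B_i$. In this case the past of $e_i$ is $\sigma_i$.
\begin{description}
\item[Case: every $p\in C$ has infinitely many events with mark $C$ in $\sigma$.] By (P2), all but finitely many of them are proposals. So for each $p$ their pasts include $\sigma_i$ for arbitrarily large $i$. By Lemma~\ref{lem:simulation}(2), some $C$-event of $\sigma$ decides. This contradicts (P1).

\item[Case: some process in $C$ has only finitely many.] The numbers of events with mark $C$ do not decrease along the play. So from some index on the due process is a fixed process $\ell$, and $\ell$ has finitely many events with mark $C$ in $\sigma$. From that index on, every proposal for $\ell$ has mark $C$, because the supports in $\Gamma_\ell$ avoid $\ell$. By (P2), $\ell$ has finitely many events in $\sigma$. Hence the proposals for $\ell$ use finitely many slots, and by (P4) there are finitely many of them.

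Thus there is an $m$ such that every $e_i$ with $i>m$ is computed by a plan in $\Gamma_\ell$. Some $\pi'\in\Gamma_\ell$, with support $W'$, is used for an infinite set $I$ of indices $i>m$. We take $I$ to contain all these indices. Then
\[
(\sigma_i\res W',\;B_i\cap W',\;v_i)_{i\in I}
\]
is a play of $\pi'$ with proposals $(e_i)_{i\in I}$. Its seed consists of $X$ and the samples of $e_1,\dots,e_m$. Indeed, (P1) and (P4) are inherited, and (P3) holds by the choice of $\pi'$ in $\nxt_\pi$. Condition (P2) holds because the supports in $\Gamma_\ell$ are disjoint, so that no $e_j$ with $j>m$ and $j\notin I$ is a $W'$-event. This contradicts the termination of $\pi'$. \qedhere
\end{description}
\end{proof}

The second fact is that termination can be confirmed seed by seed. For views $X\subseteq X'$, the \emph{test of $\pi$ for $X$ in $X'$} enumerates the plays of $\pi$ with seed $X$ and looks up the samples of their proposals in $X'$. It fails as soon as a triple that is permitted by (P1)--(P4) needs a sample that $X'$ does not provide. (The slot of a proposal can be computed without its sample.) It succeeds if the enumeration ends without failure.

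\begin{lem}[Test]
\label{lem:test}
The test always halts. Let $\pi$ have a support $W\subseteq C$, and let $X\subseteq\cS$. If the test succeeds, then $\pi$ has no infinite play with seed $X$. Conversely, if there is no such play, then the test succeeds in all sufficiently late views of every correct process.
\end{lem}

\begin{proof}
By (P1), $\sigma_i$ is determined by its $W$-events. So by (P2) and (P3), the plays with seed $X$ form a finitely branching tree. By (P4), a play whose proposals lie in $\Ev(X')$ has length at most $(k+1)|\Ev(X')|$. Hence the test halts.

Since $X'$ is closed downwards, the first suitable sample of a process in $X'$ is its first suitable sample overall. So a successful test has enumerated the whole tree, which is then finite. Conversely, if there is no infinite play, then the tree is finite by K\H{o}nig's lemma. Its proposals use finitely many samples from $\cS$, and the test succeeds once $X'$ contains them.
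\end{proof}

The third fact is that a terminating plan of weight $w$ forces $w$ decisions within its support. Otherwise $w$ simulators could use the plan to contradict Theorem~\ref{thm:waitfree}. They agree on each event by the safe agreement protocol of \cite{BG93}, in which a slow simulator blocks at most one process.

\begin{lem}[Witness]
\label{lem:witness}
Let $\pi$ be terminating with support $W$ and weight $w$, and let $Z\subseteq V_0$ with $|Z|=w$. Then some finite configuration of $W$-events with samples in $\cS$ decides all values in $Z$.
\end{lem}

\begin{proof}
We give an algorithm for simulators $1,\dots,w$ with inputs $z_j\in Z$ and a snapshot memory. The function $\nxt_\pi$ of the fixed run is built into their code. They append records $\mathsf{enter}(j,e)$, $\mathsf{yes}(j,e)$, $\mathsf{no}(j,e)$, and $\mathsf{commit}(e)$ to their registers. Such a record belongs to the slot of $e$. A slot is \emph{open} if it has an $\mathsf{enter}$ record and no $\mathsf{commit}$ record. It is \emph{busy} if it has a record $\mathsf{enter}(j,e)$ without an answer $\mathsf{yes}(j,e)$ or $\mathsf{no}(j,e)$. Simulator $j$ repeats the following.
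\begin{enumerate}
\item Take a snapshot, and let $\sigma$ be the set of committed events. If an event of $\sigma$ decides, output its decision and stop.
\item Otherwise, if some open slot is not busy, take its record $\mathsf{yes}(j',e)$ with the least $j'$ and write $\mathsf{commit}(e)$.
\item Otherwise, let $B$ be the set of processes with an open slot, and let $e=\nxt_\pi(\sigma,B,z_j)$. Write $\mathsf{enter}(j,e)$ and take another snapshot. If it shows a $\mathsf{yes}$ record for the slot of $e$, write $\mathsf{no}(j,e)$. Else write $\mathsf{yes}(j,e)$.
\end{enumerate}
We check three invariants by induction along an execution.

\emph{At most one event is committed per slot.} The first answer for a slot is $\mathsf{yes}$, so item~2 is well defined. Consider the first moment at which the slot has an $\mathsf{enter}$ record and is not busy. It then has a $\mathsf{yes}$ record, and every simulator that enters later answers $\mathsf{no}$. So the $\mathsf{yes}$ records no longer change, and all executions of item~2 for this slot choose the same event.

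\emph{The committed events form a configuration of $W$-events, with samples in $\cS$ and values among the inputs.} The past of a committed event consists of committed events. Let $e$ and $e'$ be committed with slots $(p,i)$ and $(p,i')$, where $i<i'$. The past of $e'$ contains an event with slot $(p,i)$, and by the first invariant this event is $e$. The remaining claims follow from the definition of $\nxt_\pi$.

\emph{In item~3 we have $B\subseteq W$ and $|B|<w$, and $j$ has not entered the slot of $e$ before.} In the snapshot of item~1 all open slots are busy. Every other simulator keeps at most one slot busy, and $j$ keeps none. The slot of $e$ has no $\mathsf{commit}$ record in this snapshot, and it is not open because its process is not in $B$. So it has no $\mathsf{enter}$ record.

Order the executions of item~3 by their snapshots in item~1. By the invariants and since $w\le k+1$, the triples $(\sigma,B,z_j)$ form a play of $\pi$ with empty seed. As $\pi$ is terminating, there are finitely many of them. So finitely many slots are entered, and each simulator executes item~2 at most once per slot. Hence every simulator that keeps taking steps outputs a value. All outputs are decided by the final committed configuration, and by Lemma~\ref{lem:simulation}(1) they are inputs.

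By Theorem~\ref{thm:waitfree}, some execution has $w$ distinct outputs. Its committed configuration decides all values in $Z$.
\end{proof}

\subsection{The Emulation}

Each process starts with all counters at $0$. For every plan $\pi$ it stores a view $X_\pi$, which is initially empty. In every step, with current view $X'$, it checks the following for each plan $\pi$ with support $W$ and weight $w$.
\begin{enumerate}
\item[(E1)] $X'\setminus X_\pi$ contains a sample of every process in $W$.
\item[(E2)] The test of $\pi$ for $X_\pi$ in $X'$ succeeds.
\item[(E3)] For every $Z\subseteq V_0$ with $|Z|=w$, some configuration of $W$-events from $\Ev(X')$ decides all values in $Z$.
\end{enumerate}
All three are finite checks. If they hold, the plan \emph{fires}: the process announces $(W,w)$ and sets $X_\pi$ to $X'$. By (E3) and Lemma~\ref{lem:simulation}(1), this happens only for $w\le k$.

\begin{lem}[Recurrence]
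\label{lem:recurrence}
A pair $(W,w)$ is recurrent iff it is the support and weight of a terminating plan.
\end{lem}

\begin{proof}
Let $\pi$ be terminating, and consider a correct process with any stored view $X_\pi$. Each of the three conditions holds in all sufficiently late views: (E1) because $W\subseteq C$, (E2) by Lemma~\ref{lem:test}, and (E3) by Lemma~\ref{lem:witness}. So $\pi$ fires again, and hence infinitely often.

Conversely, let $(W,w)$ be recurrent. There are finitely many plans, so some plan $\pi$ with this support and weight fires infinitely often at a correct process. By (E1), every process in $W$ takes infinitely many samples, so $W\subseteq C$. Every finite $X\subseteq\cS$ is eventually contained in $X_\pi$. By (E2) at the next firing and Lemma~\ref{lem:test}, $\pi$ has no infinite play with seed $X$.
\end{proof}

\begin{thm}[Necessity]
\label{thm:necessary}
If $D$ solves $k$-set agreement in $\cE$ with reliable links, then $\PQ_k$ can be emulated from $D$ in $\cE$ with fair-lossy links.
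\end{thm}

\begin{proof}
We verify the conditions of Definition~\ref{def:pq}.
\begin{description}
\item[Packing.] Assume that $(W_1,w_1),\dots,(W_m,w_m)$ are announced, that the $W_i$ are pairwise disjoint, and that $\sum_i w_i>k$. Choose sets $Z_i\subseteq V_0$ with $|Z_i|=w_i$ that together cover $V_0$. By (E3) there are finite configurations $\sigma_i$ of $W_i$-events that decide all values in $Z_i$. No process has events in two of them, so their union is a configuration. It decides $k+1$ values, which contradicts Lemma~\ref{lem:simulation}(1).

\item[Completeness.] This follows from Lemma~\ref{lem:recurrence}.

\item[Pivot.] Let $m=\nu_{\cR}(\Pi)$. By Packing, $m\le k$. Assume that $\cR$ has no pivot. By Completeness, for every $\ell\in C$ there is then a packing in $C-\ell$ of weight $m$ with members from $\cR$. By Lemma~\ref{lem:recurrence}, it corresponds to a set $\Gamma_\ell$ of terminating plans, which is empty if $m=0$. So $(C,m+1,(\Gamma_\ell)_{\ell\in C})$ is a plan, and by Lemma~\ref{lem:escalation} it is terminating. By Lemma~\ref{lem:recurrence}, $(C,m+1)$ is recurrent. This contradicts the definition of $m$. \qedhere
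\end{description}
\end{proof}

Combining both directions, we obtain our main result.

\begin{thm}[Weakest Failure Detector]
\label{thm:main}
For all $1\le k<n$ and in every environment, $\PQ_k$ is the weakest failure detector for $k$-set agreement in message passing, both with reliable and with fair-lossy links. The same holds for the finite-range detector $\PL_k$.
\end{thm}

\begin{proof}
By Theorems~\ref{thm:sufficient} and \ref{thm:necessary} and Lemma~\ref{lem:lists}.
\end{proof}

Any two weakest detectors can be emulated from each other. So $\PQ_1$ is equivalent to $(\Sigma,\Omega)$ \cite{DFG10}, and $\PQ_{n-1}$ is equivalent to the loneliness detector if any number of processes may crash \cite{DFGT08}.

\section{Systems without Failure Detectors}
\label{sec:application}

To illustrate the theorem we consider system requirements that only restrict who may crash. Let $\cK$ be a non-empty family of non-empty subsets of $\Pi$, and let $\cE(\cK)$ consist of all crash patterns with $C\in\cK$. We do not assume that $\cK$ is closed under supersets. For $Y\in\cK$ and $W\subseteq\Pi$ define, by recursion on the size of the sets,
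\begin{align*}
w(Y)&=1+\min_{\ell\in Y}h(Y-\ell),\\
h(W)&=\max\Big\{\textstyle\sum_i w(Y_i)\;\Big|\;Y_i\in\cK\text{ are pairwise disjoint subsets of }W\Big\},
\end{align*}
where the empty sum is $0$. The first line accounts for contention and the second for partition. For shared memory, the answer of \cite{GK10} is the same recursion with the sum replaced by a maximum.

\begin{thm}[Agreement Power]
\label{thm:power}
Without a failure detector, $k$-set agreement is solvable in $\cE(\cK)$ iff $h(\Pi)\le k$. This holds both for reliable and for fair-lossy links.
\end{thm}

\begin{proof}
Having no detector amounts to having one with constant output. By Theorem~\ref{thm:main}, the problem is therefore solvable iff $\PQ_k$ can be emulated without a detector.

Let $h(\Pi)\le k$. For each $Y\in\cK$, a process announces $(Y,w(Y))$ whenever it has received a message from every member of $Y$ since its previous announcement of this pair. Packing holds by assumption. The pair is recurrent iff $Y\subseteq C$, so Completeness holds and $\nu_{\cR}(W)=h(W\cap C)$. Since $C\in\cK$, we have $h(C)\ge w(C)>h(C-\ell)$ for some $\ell\in C$. This process is a pivot.

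Conversely, fix an emulation of $\PQ_k$. Every finite sequence of its steps extends to a run whose set of correct processes is any given $Y\in\cK$, by letting the others crash at the end of the sequence. We claim that every finite sequence has a finite continuation by steps of $Y$ that announces all members of a packing in $Y$ of weight at least $w(Y)$.

The proof of the claim is by induction on $|Y|$. We continue the given sequence by repeating the following forever. For each $Y'\in\cK$ with $Y'\subsetneq Y$, append a continuation given by the induction hypothesis. Then let every process in $Y$ take a step that receives all its pending messages. The result is a run with reliable links and $C=Y$. For each such $Y'$, one packing in $Y'$ of weight at least $w(Y')$ is announced in infinitely many repetitions, so its members are recurrent. Hence $\nu_{\cR}(Y-\ell)\ge h(Y-\ell)$ for all $\ell\in Y$. By Completeness and Pivot, $\nu_{\cR}(Y)\ge w(Y)$. A finite initial part of the continuation announces all recurrent quorums, which proves the claim.

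Now apply the claim successively to pairwise disjoint sets $Y_i\in\cK$ that attain $h(\Pi)$, and extend the result to a run. In this run $\nu_{\cA}(\Pi)\ge h(\Pi)$. By Packing, $h(\Pi)\le k$.
\end{proof}

For example, arrange five processes in a ring. Suppose that either nobody crashes or exactly two neighbours survive. Each pair of neighbours has weight $1$. Removing any process leaves two disjoint pairs, so $w(\Pi)=3$ and $h(\Pi)=3$. Hence $2$-set agreement is unsolvable. Neither of the two obstacles explains this alone: there are no three disjoint sets of survivors, and the recursion for shared memory yields $2$.

\section{Conclusions}

We determined the weakest failure detector for $k$-set agreement in message passing, for all $k$ and all environments. The information about crashes that is necessary and sufficient is a bound on the weight of disjoint quorums, together with a pivot among the recurrent ones. It does not change under fair message loss. For session types, this identifies the least assumption on failure detection under which roles that propose branches can be kept within $k$ of them.

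We made no attempt at efficiency. The detector has exponentially many counters, and the algorithm nests switches to a depth linear in $n$. It is open whether there is an equivalent detector with short outputs that supports an algorithm of polynomial cost.

Failure patterns in FTMPST are more general than failure detectors, since they may inspect queues and other parts of the current state. Our necessity result does not cover this additional freedom. It would also be interesting to turn bounded branching into a type constructor, and to study links that may fail permanently between correct processes.

\end{document}
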